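# $p$-norm flows and $p$-Laplacians in subpolynomial depth, via smoothed $q$-norm problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give parallel high-accuracy algorithms for weighted $\ell_p$-norm flows and graph $p$-Laplacian problems. For every fixed $1<p<\infty$, on an undirected graph with $m$ edges and polynomially bounded weights, they find a $(1+1/\mathrm{poly}(m))$-approximate solution with $m^{1+o(1)}$ work and $m^{o(1)}$ depth. To our knowledge, such a result was known only for $p=2$. For other exponents, the known high-accuracy algorithms have polynomial depth.

Our bounds grow only linearly in $\max\{p,p/(p-1)\}$. This rests on the reduction of Adil and Sachdeva from $p$-norm problems to smoothed $q$-norm problems, which allows an oracle whose cost is exponential in $q$.

Our main technical contribution is such an oracle of small depth. We build it from a low-accuracy parallel min-cost flow algorithm, using a new procedure that turns approximate flows into approximate dual potentials.

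## 1 Introduction

Many graph problems ask for a vector of least norm in an affine space determined by the graph. Let $G=(V,E)$ be undirected, with $n$ vertices, $m$ edges and incidence matrix $B\in\mathbb R^{E\times V}$. Let $W$ be a diagonal matrix of positive weights. The two basic problems are
$$\min_{B^\top f=d}\|Wf\|_p\qquad\text{and}\qquad\min_{\phi}\|W(B\phi-y)\|_p .$$
The first is the $p$-norm flow problem, which is transshipment at $p=1$ and maximum flow at $p=\infty$. The second contains the Dirichlet problem for the graph $p$-Laplacian.

At $p=2$, both are Laplacian systems. Spielman and Teng [ST04] solved these in nearly-linear time to *high accuracy*, meaning that error $\varepsilon$ costs only a factor $\mathrm{poly}(\log 1/\varepsilon)$. Peng and Spielman [PS14] obtained the same accuracy with nearly-linear work and polylogarithmic depth.

For other $p$, the sequential complexity is now understood up to $m^{o(1)}$ factors. Iterative refinement [AKPS19] led to almost-linear time for unweighted flows with large $p$ [KPSW19, AS20], and then for weighted graphs that are slightly dense [ABKS21]. Chen et al. [CKL+22] reached $m^{1+o(1)}$ time in general. These algorithms rely on long sequences of dependent recursive calls or cycle updates, and give no comparable bound on depth.

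The known parallel algorithms give up either depth or accuracy. One can combine [PS14] with the $\widetilde O_p(m^{|p-2|/(2p+|p-2|)})$ linear solves of [AKPS19], or with the refinement in [JLS22] that replaces $m$ by $n$ for the second problem when $p\ge2$. The depth is then polynomial for every $p\neq2$. Interior point methods reach depth $\widetilde O(\sqrt n)$ for linear costs [BGJV25]. Recent practical $p$-Laplacian solvers also use sequences of Laplacian solves [Sto26, Liv26], and we know of no subpolynomial worst-case bound on their length.

Small depth is known at low accuracy, for transshipment [Li20, ASZ20, RGH+22], maximum flow [AKL+24] and min-cost flow [HJL+25]. The first two have a $\mathrm{poly}(1/\varepsilon)$ dependence, and the last requires $\varepsilon\ge1/\mathrm{polylog}(m)$.

This leaves open whether any exponent other than $2$ admits high accuracy, almost-linear work and subpolynomial depth at once. We show that every exponent in $(1,\infty)$ does.

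### 1.1 Our Results

Let $U$ be the ratio of the largest weight to the smallest, let $0<\varepsilon<1/2$, and put
$$\bar p=\max\Big\{p,\frac p{p-1}\Big\},\qquad \Lambda=\log\frac{m\bar pU}{\varepsilon}.$$
Our algorithms are randomized and succeed with high probability. The $o(1)$ terms depend only on $m$.

**Weighted $p$-norm flows.**

**Theorem 1.1.** *Given $G$, $W$, a demand $d$ and $1<p<\infty$, we can compute $f$ with $B^\top f=d$ and*
$$\|Wf\|_p\le(1+\varepsilon)\min_{B^\top f'=d}\|Wf'\|_p,$$
*using $\bar p\,m^{1+o(1)}\mathrm{poly}(\Lambda)$ work and $\bar p\,m^{o(1)}\mathrm{poly}(\Lambda)$ depth.*

Thus the work is almost linear and the depth is subpolynomial whenever $\bar p\le m^{o(1)}$ and $U,1/\varepsilon\le2^{\mathrm{polylog}(m)}$. For comparison, at $p=4$ the combination of [AKPS19] and [PS14] has work $\widetilde O(m^{6/5})$ and depth $\widetilde O(m^{1/5})$.

**$p$-Laplacian problems.**

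**Theorem 1.2.** *Given $G$, $W$, $y\in\mathbb R^E$ and $1<p<\infty$, we can compute $\phi$ with*
$$\|W(B\phi-y)\|_p\le(1+\varepsilon)\min_{\phi'}\|W(B\phi'-y)\|_p,$$
*within the bounds of Theorem 1.1.*

To solve a Dirichlet problem, merge the boundary vertices into one and move their prescribed values into $y$.

**The endpoints.**

**Corollary 1.3.** *For $p\in\{1,\infty\}$, both problems can be solved within a factor $1+\varepsilon$ with $\varepsilon^{-1}m^{1+o(1)}$ work and $\varepsilon^{-1}m^{o(1)}$ depth, up to factors $\mathrm{polylog}(U/\varepsilon)$.*

**A caveat.** We count operations on real numbers, including powers and rounding, and do not analyze bit complexity. The subpolynomial factors are large: our reductions alone contribute $m^{O((\log\log m)^{-1/3})}$.

We also make no progress on exact maximum flow, which corresponds to $p=\mathrm{poly}(m)$. A subpolynomial dependence on $p$ would give almost-linear work and subpolynomial depth for directed reachability, a major open problem (see [HJL+25]).

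### 1.2 Technical Contribution

Adil and Sachdeva [AS20] showed that a $p$-norm problem can be solved to high accuracy through crude solutions of *smoothed $q$-norm problems*, which combine a quadratic term with a $q$-norm term. The smaller exponent $q$ can be chosen freely, at a loss of $m^{O(1/q)}$, and homotopy on $p$ keeps the number of calls linear in $p$. We apply this idea to depth. Our oracle costs $m^{O(q^2/\log\log m)}$, which is useless at $q=\log m$. The reduction lets us keep $q$ below
$$q_0=2+(\log\log m)^{1/3}.$$

**Theorem 1.4.** *For $2\le q\le q_0$, a feasible smoothed $q$-norm problem with $S$ scales (Definition 2.2) can be solved within a factor $S\,m^{o(1)}$, using $S\,m^{1+o(1)}$ work and $m^{o(1)}$ depth.*

We derive this from the min-cost flow algorithm of [HJL+25]. There are three obstacles.

First, a smoothed problem has a linear term that rewards flow in one direction, whereas undirected costs are symmetric. We pass to the dual, where the linear term becomes a demand. Descent on the dual then needs only a *routing oracle*, which either routes a demand cheaply or returns potentials showing that it is expensive.

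Second, the min-cost flow theorem supplies flows, and we need potentials. We obtain them by *flattening* the costs. Given a nearly optimal flow, we raise each edge's marginal cost at zero to roughly its marginal cost at that flow. We show that the cost function can then be stretched by a factor of two with almost no drop in the optimum. After $O(\log m)$ stages the costs are linear, and a transshipment solver gives the potentials.

Third, an approximate $s$–$t$ flow leaves some demand unrouted, and the remainder may be the expensive part. We route the remainders with geometrically increasing budgets, so that a certificate for any remainder is also a certificate for the original demand.

Section 3 is, in substance, the method of [AKPS19, APS19, AS20]. We prove the version we need, with weights and a linear term. Descent with a crude solver and recursion on leftover demand go back to Sherman [She13, She17]; see also [Zuz23]. Raising lengths on loaded edges is in the spirit of [GK07]. Piecewise-linear approximation of convex costs and scale reduction by spanning trees are standard [AMO93].

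## 2 Preliminaries

Graphs may have loops and parallel edges, and $m$ is an upper bound on the number of edges. We assume that $m$ is large, padding if necessary. The *cycle space* $\mathcal C=\ker B^\top$ and the *cut space* $\mathcal B=\operatorname{im}B$ are orthogonal complements. A *demand* is a vector in $\operatorname{im}B^\top$. Products and powers of vectors are entrywise.

**Definition 2.1 ($p$-norm problem).** Let $\mathcal L\in\{\mathcal C,\mathcal B\}$ and $L=W\mathcal L$. Given $x^0\in\mathbb R^E$, minimize $\|x\|_p$ over $x\in x^0+L$.

Theorems 1.1 and 1.2 are the cases $\mathcal L=\mathcal C$ and $\mathcal L=\mathcal B$.

**Definition 2.2 (Smoothed $q$-norm problem).** The input is $\mathcal L\in\{\mathcal C,\mathcal B\}$ and vectors $g$, $a\ge0$, $b>0$ in $\mathbb R^E$. Put
$$N(\Delta)=\max\Big\{\Big(\sum_ea_e\Delta_e^2\Big)^{1/2},\ \|b\Delta\|_q\Big\}.$$
A *$K$-approximate solution* is a $\Delta\in\mathcal L$ with $g^\top\Delta\ge1$ and $N(\Delta)\le K$. The instance is *feasible* if a $1$-approximate solution exists.

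Let $u_e=1/\max\{\sqrt{a_e},b_e\}$. The *scales* of the instance are the distinct values of $\lfloor\log_2u_e\rfloor$. The instance is *bounded* if all $a_e,b_e$ lie in $[m^{-3},2]$ and $\|g\|_\infty\le3m^2$.

On infeasible instances our solvers may report failure, within the same work and depth.

**Definition 2.3 (Costs).** A *cost* is an even convex function $\psi:\mathbb R\to\mathbb R_{\ge0}$ that vanishes exactly at $0$. We write $\psi'$ for its right derivative, $\psi^{-1}$ for its inverse on $[0,\infty)$, and $\psi^*$ for its convex conjugate. A cost is *tame* if it is differentiable and $t\psi'(t)\le q_0\psi(t)$ for $t\ge0$.

All costs we use are piecewise power functions, so $\psi$, $\psi'$ and $\psi^{-1}$ take $O(1)$ operations to evaluate. A tame cost satisfies, for $\lambda\ge1$,
$$\psi(\lambda t)\le\lambda^{q_0}\psi(t),\qquad \psi^*(\psi'(t))=t\psi'(t)-\psi(t)\le q_0\psi(t).\tag{1}$$

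For edge costs $\psi_e$, write $\Psi(z)=\sum_e\psi_e(z_e)$. Let $\|\cdot\|_\Psi$ be the norm with unit ball $\{\Psi\le1\}$, and let $\|\cdot\|_\Psi^*$ be its dual norm. Then
$$\|y\|^*_\Psi\le1+\Psi^*(y),\qquad\text{and}\qquad\|y\|_\Psi^*\le1\ \Longrightarrow\ \Psi^*(y)\le1.\tag{2}$$
The first claim is Young's inequality. For the second, convexity gives $y^\top z\le\max\{1,\Psi(z)\}$ for every $z$.

We use two earlier algorithms.

**Theorem 2.4 ([HJL+25, Theorem 1.1]).** *Consider an undirected graph with polynomially bounded nonnegative integer capacities and costs, vertices $s,t$, a cost budget, and $\eta\ge1/\mathrm{polylog}(m)$. With $m^{1+o(1)}$ work and $m^{o(1)}$ depth, a randomized algorithm finds an $s$–$t$ flow that respects the capacities and the budget, and whose value is within a factor $1+\eta$ of the maximum among such flows.*

Outputs can be checked for feasibility and compared. Running $O(\Lambda)$ copies in parallel therefore makes all our calls succeed with high probability, and we ignore failures from now on.

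**Theorem 2.5 ([Li20, RGH+22]).** *Given a demand $d$ and lengths $\ell>0$ of polynomially bounded ratio, one can compute, with $\widetilde O(m)$ work and polylogarithmic depth, potentials $\phi$ such that $|B\phi|\le\ell$ and*
$$d^\top\phi\ge\tfrac12\min_{B^\top z=d}\sum_e\ell_e|z_e|.$$

This is the dual half of approximate transshipment. Real inputs reduce to integer inputs by rounding to polynomial precision.

**Notation.** Fix a spanning forest $T$. Let $R_{\mathcal C}x$ be the flow on $T$ with the same demand as $x$. Let $R_{\mathcal B}x=x-B\phi$, where $B\phi$ agrees with $x$ on $T$. Each $R_{\mathcal L}$ is a matrix with entries in $\{0,\pm1\}$, with kernel $\mathcal L$, and with $x-R_{\mathcal L}x\in\mathcal L$. Minimum spanning forests, contractions and these maps all take $\widetilde O(m)$ work and polylogarithmic depth [JáJ92].

For $L=W\mathcal L$ we write $R=WR_{\mathcal L}W^{-1}$. This map has kernel $L$, and for every $p\ge1$,
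$$x-Rx\in L,\qquad\|Rx\|_p\le m^2U\|x\|_\infty .\tag{3}$$

## 3 Solving $p$-Norm Problems with a Smoothed $q$-Oracle

Here we deduce Theorems 1.1 and 1.2 from Theorem 1.4. We start from a variant of an inequality in [APS19], proved in Appendix A.

**Lemma 3.1.** *Let $p\ge2$ and $D(x,t)=|x+t|^p-|x|^p-p|x|^{p-2}xt$. For all real $x,t$,*
$$\max\Big\{\frac p6|x|^{p-2}t^2,\ |t/2|^p\Big\}\le D(x,t)\le2|x|^{p-2}(pt)^2+|pt|^p.$$

**Lemma 3.2.** *Let $p\ge2$ and $F(x)=\|x\|_p^p-p\,c^\top x$, and let $F^*$ be the minimum of $F$ on $x^0+L$. Suppose that $F(x^0)-F^*\le p$, and that $\|x\|_p^{p-1}\le p$ for every $x\in x^0+L$ with $F(x)\le F(x^0)$. Then Algorithm 1 finds $x\in x^0+L$ with $F(x)\le\min\{F(x^0),F^*+\varepsilon\}$, within the bounds of Theorem 1.1.*

The algorithm uses $q=\min\{p,q_0\}$ and a parameter $K=\Lambda m^{o(1)}$ fixed in the proof.

> **Algorithm 1 (Refinement).** Start at $x=x^0$ and repeat $O(pK^2\log(p/\varepsilon))$ times:
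> 1. Set $g=|x|^{p-2}x-c$ and $r=|x|^{p-2}$.
> 2. For each power of two $\nu\in[\varepsilon/(16p),1]$ in parallel, apply Theorem 1.4 on $\mathcal L$ with linear term $-Wg/\nu$ and
> $$a_e=w_e^2r_e/\nu,\qquad b_e=w_e\big/\big(m^{1/q-1/p}\nu^{1/p}\big).$$
> If it returns a solution, let $\Delta_\nu$ be $W$ times that solution.
> 3. Replace $x$ by the point with least $F$ among $x$ and the points $x+\Delta_\nu/(8pK^2)$.

*Proof of Lemma 3.2.* The hypotheses give $r_e\le p$, so $w_eu_e\in[\sqrt{\nu/p},m]$. Each instance therefore has $O(\Lambda)$ scales. Let $K$ be $m^{1/q_0}$ times the approximation factor that Theorem 1.4 guarantees for this many scales.

Suppose $\delta=F(x)-F^*>\varepsilon$, and consider the power of two $\nu\in(\delta/(16p),\delta/(8p)]$. We first show that its instance is feasible. Let $x^*$ be optimal, let $\Delta^\circ=x^*-x$, and put
$$A=-p\,g^\top\Delta^\circ=\delta+\sum_eD(x_e,\Delta_e^\circ).$$
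Set $\lambda=p\nu/A\le1/8$ and $\Delta=\lambda\Delta^\circ$. Then $-g^\top\Delta=\nu$, and Lemma 3.1 gives
$$\sum_er_e\Delta_e^2\le\frac{6\lambda^2A}{p}=6\lambda\nu\le\nu,\qquad\|\Delta\|_p^p\le(2\lambda)^pA\le2p\,4^{1-p}\nu\le\nu.$$
Since $\|\Delta\|_q\le m^{1/q-1/p}\|\Delta\|_p$, the vector $W^{-1}\Delta$ shows feasibility.

Now $\|\cdot\|_p\le\|\cdot\|_q$ and $m^{1/q-1/p}\le m^{1/q_0}$. So the oracle's answer satisfies
$$-g^\top\Delta_\nu\ge\nu,\qquad\sum_er_e\Delta_{\nu,e}^2\le K^2\nu,\qquad\|\Delta_\nu\|_p^p\le K^p\nu.$$
With $\theta=1/(8K^2)$, Lemma 3.1 gives
$$F(x+\theta\Delta_\nu/p)-F(x)\le-\theta\nu+2(\theta K)^2\nu+(\theta K)^p\nu\le-\theta\nu/2.$$
Each iteration thus multiplies $\delta$ by at most $1-1/(256pK^2)$, until $\delta\le\varepsilon$. It makes $O(\Lambda)$ parallel oracle calls. ∎

We now solve the problem of Definition 2.1. Replace $x^0$ by $Rx^0$, and return $0$ if this vector vanishes. Since $R$ is constant on $x^0+L$, inequality (3) shows that $x^0$ is now within a factor $m^2U$ of optimal for every exponent.

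### 3.1 $p\ge2$

**Proof of Theorems 1.1 and 1.2 for $p\ge2$.** Following [AS20], we run through the exponents $k=p/2^j,\dots,p/2,p$, where the first lies in $[2,4)$. For each $k$, scale the problem so that the current point has $\|x\|_k=1$. Apply Lemma 3.2 with exponent $k$, with $c=0$, and with accuracy $\varepsilon(m^2U)^{-4}$.

We claim that $F^*\ge(m^2U)^{-4}$ in every stage, so that the stage ends with $\|x\|_k^k\le(1+\varepsilon)F^*$. For the first stage this follows from the choice of $x^0$. If $x$ is the output for exponent $k$ and $x^*$ is optimal for exponent $2k$, then
$$\|x\|_{2k}^{2k}\le\|x\|_k^{2k}\le4\|x^*\|_k^{2k}\le4m\|x^*\|_{2k}^{2k}.$$
Hence $F^*\ge1/(4m)$ in the next stage. The exponents sum to at most $2p$, which gives the stated bounds. ∎

### 3.2 $p<2$

**Proof of Theorems 1.1 and 1.2 for $p<2$.** Let $k=p/(p-1)$, and scale so that $\|x^0\|_p=1$. The optimum $\mathrm{OPT}$ then lies in $[1/(m^2U),1]$.

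Minimize $F(y)=\|y\|_k^k-k\,y^\top x^0$ over $L^\perp=W^{-1}\mathcal L^\perp$, starting from $0$. We have $F(y)\ge\|y\|_k^k-k\|y\|_k\ge-k$, so both hypotheses of Lemma 3.2 hold. We obtain $y$ with $F(y)\le\min\{0,F^*+\varepsilon'\}$, where $\varepsilon'<1/2$ is chosen below.

Put $\tilde x=|y|^{k-2}y$ and $g=\tilde x-x^0$, and output $x=\tilde x-Rg$. By (3), $x\in x^0+L$.

Let $g_\perp$ be the orthogonal projection of $g$ onto $L^\perp$. Consider a step from $y$ of Euclidean length $t/k$ in the direction $-g_\perp$, with $t\le1$. Since $|y_e|^{k-2}\le k$, Lemma 3.1 shows that it changes $F$ by at most $-t\|g_\perp\|_2+3kt^2$. Taking $t=\sqrt{\varepsilon'}$ gives $\|g_\perp\|_2\le4k\sqrt{\varepsilon'}$. As $Rg=Rg_\perp$, we get
$$\|x-\tilde x\|_p\le\zeta:=4km^2U\sqrt{\varepsilon'}.$$

The quantity $y^\top x$ is constant on $x^0+L$. So for $y\ne0$, Hölder's inequality gives
$$\mathrm{OPT}\ge\frac{y^\top x}{\|y\|_k}\ge\|y\|_k^{k-1}-\zeta=\|\tilde x\|_p-\zeta\ge\|x\|_p-2\zeta.$$
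If $y=0$, then $\|x\|_p\le\zeta$ directly. Choose $\varepsilon'$ so that $2\zeta=\varepsilon/(m^2U)$. Then $\log(1/\varepsilon')=O(\Lambda)$ and $\|x\|_p\le(1+\varepsilon)\mathrm{OPT}$. ∎

**Proof of Corollary 1.3.** For $p\ge2$, the $\ell_p$ and $\ell_\infty$ norms agree within a factor $m^{1/\bar p}$. For $p\le2$, the same holds for $\ell_p$ and $\ell_1$. Take $\bar p=\Theta(\varepsilon^{-1}\log m)$. ∎

## 4 Solving Smoothed $q$-Norm Problems with a Routing Oracle

In this section we prove Theorem 1.4 from the following result, which is proved in Section 5.

**Theorem 4.1 (Routing oracle).** *Let the $\psi_e$ be tame costs with $m^{-O(1)}\le\psi_e^{-1}(1)\le m^{O(1)}$, and let $d$ be a demand with $\|d\|_1\le m^{O(1)}$. With $m^{1+o(1)}$ work and $m^{o(1)}$ depth, we can find one of the following:*

- *a flow $z$ with $B^\top z=d$ and $\Psi(z)\le1$;*
- *potentials $\phi$ with $\Psi^*(B\phi)\le1$ and $d^\top\phi\ge1/\kappa$.*

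*Here $\kappa=2^{O(q_0\log m/\log\log m)}$.*

In our calls, the $O(1)$ exponents are absolute constants.

For a smoothed instance, define costs $\gamma_e$ by
$$\gamma_e'(t)=\tfrac12\max\{a_et,\ b_e^qt^{q-1}\}\qquad(t\ge0).$$
Let $\Gamma=\sum_e\gamma_e$, and let $\sigma_e=(\gamma_e^*)'$ be the inverse of $\gamma_e'$. The next two lemmas are proved in Appendix B.

**Lemma 4.2.** *For a bounded instance, the following hold.*

1. *If $N(\Delta)\le1$, then $\Gamma(\Delta)\le1/2$. If $\Gamma(\Delta)\le1/2$, then $N(\Delta)\le2$.*
2. *Both $\gamma_e$ and $\gamma_e^*$ are tame, and their inverses at $1$ lie in $[m^{-O(1)},m^{O(1)}]$. Also $\gamma_e(t)\ge a_et^2/4$ and $t\gamma_e'(t)\ge2\gamma_e(t)$.*
3. *For $0\le\theta\le1$ and all $y,v\in\mathbb R^E$,*
$$\Gamma^*(y-\theta v)\le\Gamma^*(y)-\theta\,\sigma(y)^\top v+2\theta^{q/(q-1)}\Gamma^*(v).$$

**Lemma 4.3.** *Given an instance with $S$ scales, with $\widetilde O(Sm)$ work and polylogarithmic depth we can either find a $1$-approximate solution or construct $S$ bounded instances with two properties. If the given instance is feasible, so is one of them. A $K$-approximate solution to any of them yields a $3SK$-approximate solution to the given instance.*

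It remains to solve bounded instances.

**Lemma 4.4.** *For $2\le q\le q_0$, a feasible bounded instance can be solved within a factor $16\kappa$, with $m^{1+o(1)}$ work and $m^{o(1)}$ depth.*

Let $\Delta^*\in\mathcal L$ show feasibility, so that $g^\top\Delta^*\ge1$ and $\Gamma(\Delta^*)\le1/2$. We treat the two spaces separately.

### 4.1 The cut space

**Proof of Lemma 4.4 for $\mathcal L=\mathcal B$.** Call the routing oracle with $\psi_e=4\gamma_e^*$ and $d=B^\top g$. If it returned a flow $z$, then $g-z\in\mathcal C$ would give
$$1\le g^\top\Delta^*=z^\top\Delta^*\le\Gamma^*(z)+\Gamma(\Delta^*)\le\tfrac14+\tfrac12,$$
which is impossible. So it returns $\phi$ with $\Psi^*(B\phi)=4\Gamma(B\phi/4)\le1$ and $g^\top B\phi\ge1/\kappa$. By Lemma 4.2(1), $\Delta=\kappa B\phi$ is an $8\kappa$-approximate solution. ∎

### 4.2 The cycle space

Adding an element of $\mathcal B$ to $g$ does not change its inner product with any circulation. We use this freedom to shrink $g$ until a good circulation appears.

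> **Algorithm 2 (Dual descent).** Start at $y=g$ and repeat:
> 1. Set $H=\Gamma^*(y)$ and $f=\sigma(y)$. If $H<1/2$, report failure.
> 2. Call the routing oracle with $\psi_e(t)=\gamma_e(4t)/H$ and $d=B^\top f$.
> 3. If it returns a flow $z$, output $\Delta=2(f-z)/H$.
> 4. If it returns $\phi$, replace $y$ by $y-\theta HB\phi/4$, where $\theta=(16\kappa)^{-(q-1)}$.

**Proof of Lemma 4.4 for $\mathcal L=\mathcal C$.** We always have $y\in g+\mathcal B$. Hence $H\ge y^\top\Delta^*-\Gamma(\Delta^*)\ge1/2$, and the algorithm does not report failure.

Initially $H\le\sum_eg_e^2/a_e\le m^{O(1)}$, and we show below that $H$ decreases. Since $y^\top f=H+\Gamma(f)$ and $y^\top f\ge2\Gamma(f)$, we have $\Gamma(f)\le H$. With Lemma 4.2(2), these bounds verify the hypotheses of Theorem 4.1.

Suppose the oracle returns a flow $z$, so that $\Gamma(4z)\le H$. Then $\Delta$ is a circulation. Young's inequality gives $y^\top z\le(H+H)/4$, and so
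$$g^\top\Delta=y^\top\Delta\ge\frac2H\Big(H-\frac H2\Big)=1.$$
By convexity, $\Gamma((f-z)/2)\le H$. As $1/(2H)\le1$, it follows that $\Gamma(\Delta/8)\le1/2$. Thus $N(\Delta)\le16$.

Suppose instead that it returns $\phi$, and let $v=HB\phi/4$. We have $\Psi^*(B\phi)=\Gamma^*(v)/H$. Therefore $\Gamma^*(v)\le H$ and $f^\top v\ge H/(4\kappa)$. Lemma 4.2(3) now gives
$$\Gamma^*(y-\theta v)\le H-\frac{\theta H}{4\kappa}+\frac{\theta H}{8\kappa}\le\big(1-(16\kappa)^{-q}\big)H.$$
The number of iterations is therefore at most
$$O\big((16\kappa)^q\log m\big)\le2^{O(q_0^2\log m/\log\log m)}=m^{o(1)}.\qquad∎$$

**Proof of Theorem 1.4.** Apply Lemma 4.3, and run Lemma 4.4 on the resulting instances in parallel. The approximation factor is $48\kappa S=Sm^{o(1)}$. ∎

## 5 A Routing Oracle from Approximate Min-Cost Flow

We now prove Theorem 4.1. The first step restates Theorem 2.4 for convex costs, with a price on unrouted demand. Its proof is a discretization, given in Appendix C.

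**Lemma 5.1.** *Let the $h_e$ be arbitrary costs, $d\neq0$ a demand, $P>0$, and $\eta\ge1/\mathrm{polylog}(m)$. Put*
$$\Phi(z)=\sum_eh_e(z_e)+P\|d-B^\top z\|_1.$$
*With $m^{1+o(1)}$ work and $m^{o(1)}$ depth, we can find $z$ with $\Phi(z)\le\min\Phi+\eta P\|d\|_1$.*

The second step is flattening. Let $M=\lceil\log m\rceil$ and $K_0=4q_0(3/2)^{q_0}$.

**Lemma 5.2.** *Under the hypotheses of Theorem 4.1, with $d\neq 0$ and within the same work and depth, Algorithm 3 finds one of the following:*

- *a flow $z$ with $\|z\|_\Psi\le1$ and $\|d-B^\top z\|_1\le\|d\|_1/M$;*
- *potentials $\phi$ with $\|B\phi\|^*_\Psi\le1$ and $d^\top\phi\ge1/(4K_0)$.*

It is important that $K_0=M^{o(1)}$, since we will lose a factor $O(K_0)$ each time the demand shrinks by a factor $M$.

Set $P=M/\|d\|_1$ and $\alpha_{0,e}=\psi_e^{-1}(1/m)$. By convexity, $\alpha_{0,e}\ge\psi_e^{-1}(1)/m$. We can therefore choose a positive integer $J=O(\log m)$ with $2^J\alpha_{0,e}\ge\|d\|_1$ for all $e$. Put $\xi=1/(8J)$. Given a vector $\alpha_j$, define
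$$h_{j,e}(t)=\int_0^{|t|}\psi_e'\big(\max\{\alpha_{j,e},\,2^{-j}s\}\big)\,ds,\qquad\Phi_j(z)=\sum_eh_{j,e}(z_e)+P\|d-B^\top z\|_1 .$$

> **Algorithm 3 (Flattening).**
> 1. For $j=0,\dots,J-1$, use Lemma 5.1 with $\eta=\xi/M$ to find $z_j$ such that $A_j:=\Phi_j(z_j)\le\min\Phi_j+\xi$. Then set
> $$\alpha_{j+1,e}=\max\{\alpha_{j,e},\ \tfrac32\,2^{-j}|z_{j,e}|\}.$$
> 2. If $A_0\le1$, output $z_0$.
> 3. Otherwise let $A=\max_jA_j$ and $\ell_e=\psi_e'(\alpha_{J,e})$. Obtain $\phi_0$ from Theorem 2.5, and output $\phi_0/(K_0A)$.

*Proof of Lemma 5.2.* From the definition,
$$h_{j,e}(t)\ge2^j\psi_e(2^{-j}t).\tag{4}$$
If $A_0\le1$, then $\Psi(z_0)\le1$ and $P\|d-B^\top z_0\|_1\le1$, which is the first outcome. Assume from now on that $A_0>1$.

*The optimum barely drops.* Fix $j$ and $e$, and write $s=|z_{j,e}|$. We claim that for all $t\ge0$,
$$h_{j,e}\big(\tfrac34s+\tfrac14t\big)\le\tfrac34h_{j,e}(s)+\tfrac14h_{j+1,e}(t).\tag{5}$$
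At $t=0$ this is convexity. For $t>0$, we have $\tfrac34s+\tfrac14t\le\max\{\tfrac32s,\tfrac12t\}$, and hence
$$h_{j,e}'\big(\tfrac34s+\tfrac14t\big)\le\psi_e'\big(\max\{\alpha_{j,e},\ \tfrac32\,2^{-j}s,\ 2^{-j-1}t\}\big)=h_{j+1,e}'(t).$$
So the left side of (5) grows no faster in $t$ than the right side, which proves the claim.

Sum (5) over the edges and use convexity of the penalty. For every $z$, this gives
$$A_j-\xi\le\Phi_j\big(\tfrac34z_j+\tfrac14z\big)\le\tfrac34A_j+\tfrac14\Phi_{j+1}(z).$$
Thus $\min\Phi_{j+1}\ge A_j-4\xi$. Since $A_{j+1}\ge\min\Phi_{j+1}$, we can iterate from the index that attains $A$ to get
$$\min\Phi_J\ge A-4J\xi\ge A/2.$$

*The last problem is linear.* By the choice of $J$, we have $h_{J,e}(t)=\ell_e|t|$ whenever $|t|\le\|d\|_1$. An optimal transshipment $z$ for the lengths $\ell$ is acyclic, so $|z_e|\le\|d\|_1$ on every edge. Its cost therefore equals $\Phi_J(z)$, which is at least $A/2$.

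*The lengths are small.* Each $\alpha_{J,e}$ is the maximum of $\alpha_{0,e}$ and the numbers $\tfrac32\,2^{-j}|z_{j,e}|$. By (1) and (4),
$$\Psi(\alpha_J)\le\Psi(\alpha_0)+\sum_j\Psi\big(\tfrac32\,2^{-j}z_j\big)\le1+(3/2)^{q_0}\sum_j2^{-j}A_j\le3(3/2)^{q_0}A.$$
Then (1) and (2) give
$$\|\ell\|_\Psi^*\le1+q_0\Psi(\alpha_J)\le K_0A.$$

To apply Theorem 2.5 we need lengths of polynomial ratio. On one side, $\ell_e\ge\psi_e(\alpha_{0,e})/\alpha_{0,e}\ge1/(m\,\psi_e^{-1}(1))$. On the other, $\ell_e\,\psi_e^{-1}(1)\le\|\ell\|^*_\Psi\le K_0A$, and $A\le M+1$ because $\Phi_j(0)=M$.

So we obtain $\phi_0$ with $|B\phi_0|\le\ell$ and $d^\top\phi_0\ge A/4$. The dual norm is monotone in the absolute values of the entries, so $\|B\phi_0\|_\Psi^*\le K_0A$. Dividing by $K_0A$ gives the second outcome. ∎

**Proof of Theorem 4.1.** Let $u=\min_e\psi_e^{-1}(1)$. Choose $I=O(\log m/\log\log m)$ with $M^I\ge2m\|d\|_1/u$. Set
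$$\rho=16K_0,\qquad\beta_j=\rho^{\,j-I},\qquad\kappa=\rho^{\,I+1}=2^{O(q_0\log m/\log\log m)}.$$

Start from $d_0=d$. In round $j=0,\dots,I-1$, apply Lemma 5.2 to the demand $d_j$ and the costs $\psi_e(\cdot/\beta_j)$. These costs satisfy its hypotheses because $m^{-o(1)}\le\beta_j\le1$. If it returns a flow $z_j$, set $d_{j+1}=d_j-B^\top z_j$. (If $d_j=0$, take $z_j=0$.) We then have $\|z_j\|_\Psi\le\beta_j$ and $\|d_{j+1}\|_1\le\|d_j\|_1/M$.

Suppose round $j$ returns potentials. Multiplying them by $\beta_j$ gives $\phi$ with $\|B\phi\|_\Psi^*\le1$ and $d_j^\top\phi\ge4\beta_j/\rho$. Hence
$$d^\top\phi=d_j^\top\phi+\sum_{i<j}z_i^\top B\phi\ \ge\ \frac{4\beta_j}\rho-\sum_{i<j}\beta_i\ \ge\ \frac{2\beta_j}\rho\ \ge\ \frac1\kappa .$$
By (2), $\Psi^*(B\phi)\le1$, and we output $\phi$.

Otherwise every round returns a flow. Route $d_I$ on a spanning forest, which gives a flow of norm at most $m\|d_I\|_1/u\le1/2$. Adding the flows $z_j$, we obtain a flow that meets $d$ and has norm at most $1/2+2/\rho\le1$. ∎

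## A Proofs from Section 3

**Proof of Lemma 3.1.** The case $x=0$ is immediate. By symmetry and homogeneity, take $x=1$. Then
$$D=p(p-1)t^2\int_0^1(1-\tau)|1+\tau t|^{p-2}\,d\tau\le\tfrac12p^2t^2(1+|t|)^{p-2}.$$
If $|t|\le1/(p-1)$, then $(1+|t|)^{p-2}\le4$. Otherwise $1+|t|\le p|t|$. This proves the upper bound.

For the quadratic lower bound there are three cases.

- If $t\ge-1$, then $|1+\tau t|\ge1-\tau$, so $D\ge(p-1)t^2$.
- If $t=-s$ with $1\le s\le3$, then $D=(s-1)^p+ps-1\ge ps/2\ge ps^2/6$.
- If $t=-s$ with $s\ge3$, then $D\ge2^{p-2}(s-1)^2\ge\frac p2\cdot\frac49s^2$.

For $|t|\le2$, the quadratic bound gives $D\ge(t/2)^2\ge|t/2|^p$. For $t\ge2$, using $|1+\tau t|\ge\tau t$ in the integral gives $D\ge t^p$. For $t=-s\le-2$, we have $D\ge(s-1)^p\ge(s/2)^p$. ∎

## B Proofs from Section 4

**Proof of Lemma 4.2.** We drop the subscript $e$. Integrating $\gamma'$ gives
$$\max\Big\{\frac{at^2}4,\frac{|bt|^q}{2q}\Big\}\le\gamma(t)\le\frac{at^2}4+\frac{|bt|^q}{2q}.$$
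Part 1 follows, since $q^{1/q}\le2$. These bounds also give $u\le\gamma^{-1}(1)\le2/\sqrt a$ and $\gamma^*(y)\le y^2/a$. Together with Young's inequality, they yield
$$\sqrt a\le(\gamma^*)^{-1}(1)\le2/\gamma^{-1}(1).$$

For $t\ge0$ and $\theta\in[0,1]$, we have $\theta^{q-1}\gamma'(t)\le\gamma'(\theta t)\le\theta\gamma'(t)$. Integrating over $\theta$ gives $2\gamma(t)\le t\gamma'(t)\le q\gamma(t)$. The function $\sigma$ is odd, and for $y\ge0$,
$$\sigma(y)=\min\{2y/a,\ (2y/b^q)^{1/(q-1)}\}.$$
This is concave, so $y\sigma(y)\le2\gamma^*(y)$. Part 2 follows.

For part 3, we claim that $|\sigma(y+s)-\sigma(y)|\le2\sigma(|s|)$. If $y$ and $y+s$ have the same sign, this follows from concavity. Otherwise both have absolute value at most $|s|$. Integrating the claim gives
$$\gamma^*(y+s)\le\gamma^*(y)+\sigma(y)s+2\gamma^*(s).$$
Finally, $\sigma(\theta v)\le\theta^{1/(q-1)}\sigma(v)$ for $v\ge0$, so $\gamma^*(\theta v)\le\theta^{q/(q-1)}\gamma^*(v)$. Take $s=-\theta v$ and sum over the edges. ∎

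**Proof of Lemma 4.3.** Note that $|\Delta_e|\le u_eN(\Delta)$ and $N(\Delta)\le\sum_e|\Delta_e|/u_e$.

Let $T$ be a maximum spanning forest for $u$ if $\mathcal L=\mathcal C$, and a minimum one if $\mathcal L=\mathcal B$. Put $\hat g=R_{\mathcal L^\perp}g$, which defines the same linear function on $\mathcal L$ as $g$. Each nonzero row $\chi_e$ of $R_{\mathcal L^\perp}$ is a fundamental cycle or a fundamental cut, and lies in $\mathcal L$. By the choice of $T$, the edge $e$ minimizes $u$ on the support of $\chi_e$.

If $|\hat g_e|u_e\ge m$ for some $e$, then $\chi_e/\hat g_e$ is a $1$-approximate solution. So assume $|\hat g_e|\le m/u_e$ for all $e$.

For each scale $k$, restrict to the vectors of $\mathcal L$ that vanish on all edges with $u_e<2^k$. This means deleting those edges if $\mathcal L=\mathcal C$, and contracting them if $\mathcal L=\mathcal B$. On the remaining edges, set
$$a'=4^ka+m^{-3},\qquad b'=2^kb+m^{-2},\qquad g'=3S\,2^k\hat g.$$
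This instance is bounded, because $S\le m$. Its norm $N'$ satisfies
$$N(2^k\Delta')\le N'(\Delta')\le N(2^k\Delta')+\|\Delta'\|_\infty/m.$$
So a $K$-approximate solution $\Delta'$ gives the $3SK$-approximate solution $3S\,2^k\Delta'$ of the original instance.

Now let $\Delta^*$ show that the original instance is feasible. Write $\Delta^*=\sum_i\lambda_i\chi^i$, where $\lambda_i>0$ and each $\chi^i\in\mathcal L\cap\{0,\pm1\}^E$ is nonzero and agrees in sign with $\Delta^*$ on its support. For circulations this is the cycle decomposition. For $\Delta^*=B\phi$ it is the decomposition into level sets of $\phi$.

Let $\Delta_k$ be the sum of those terms for which the least $u_e$ on the support lies in $[2^k,2^{k+1})$. Some scale $k$ has $\hat g^\top\Delta_k\ge1/S$. This $\Delta_k$ vanishes on the removed edges, and $N(\Delta_k)\le1$ because the signs agree. Each of its terms uses an edge with $u_e<2^{k+1}$, so
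$$\|\Delta_k\|_\infty\le\sum_{e:\,u_e<2^{k+1}}|\Delta_e^*|\le m2^{k+1}.$$
Thus $\Delta'=\Delta_k/(3\cdot2^k)$ has $N'(\Delta')\le1$ and $g'^\top\Delta'\ge1$. ∎

## C Proofs from Section 5

**Proof of Lemma 5.1.** Rescale so that $\|d\|_1=P=1$, and assume that $1/\eta$ is an integer. It suffices to achieve error $11\eta$.

Put $\tau=\eta/m$ and $t_0=0$. Let $t_{i+1}$ be the least multiple of $\tau$ exceeding $(1+\eta)t_i$, and stop once $t_i\ge1$. There are $O(\eta^{-1}\log m)$ breakpoints, and $t_{i+1}\le(1+\eta)t_i+\tau$.

*The network.* For each $e$ and each interval $[t_i,t_{i+1}]$ with $h_e'(t_i)\le2$, create a copy of $e$ with capacity $t_{i+1}-t_i$. Its cost is $h_e'(t_i)$, rounded up to a multiple of $\tau$. Join a new source to each $v$ with $d_v>0$, and a new sink to each $v$ with $d_v<0$. These edges have cost zero and capacity $|d_v|$, rounded down to a multiple of $\tau$.

In units of $\tau$, all capacities and costs are polynomially bounded integers, and parallel edges can be subdivided. Apply Theorem 2.4 in parallel for every budget in $\{0,\eta,2\eta,\dots,1+2\eta\}$. Convert each answer as described below, and keep the one with least $\Phi$.

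*A good flow exists.* Let $z^*$ be a minimizer of $\Phi$ with least $\ell_1$ norm, and decompose it into paths and cycles that agree with it in sign. There are no cycles, since they could be removed.

No vertex has net outflow above $\max\{d_v,0\}$. Otherwise we could slightly reduce the flow on a path starting there. This would lower the penalty at that vertex by at least as much as it raises the penalty at the other end, contradicting the choice of $z^*$. The same argument applies to inflows.

So $z^*$ carries some amount $F^*\le1/2$ from positive to negative demands, and
$$\Phi(z^*)=H^*+1-2F^*,\qquad H^*=\sum_eh_e(z^*_e)\le1.$$
Also $h_e'(t)\le2$ for $t<|z_e^*|$, since reducing $|z_e^*|$ raises the penalty at rate at most $2$.

We can therefore place $z^*$ on the copies, in order, at cost at most $H^*+\eta$. Trimming paths to fit the rounded source and sink capacities loses at most $2m\tau=2\eta$ in value. For a suitable budget, Theorem 2.4 thus returns a flow of cost at most $H^*+2\eta$ and value $F\ge F^*-3\eta$.

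*Converting the answer.* Let $z_e$ be the net flow over the copies of $e$. The source and sink edges have capacity at most $|d_v|$, so $\|d-B^\top z\|_1=1-2F$. Define
$$\hat z_e=\operatorname{sign}(z_e)\,\frac{\max\{|z_e|-\tau,0\}}{1+\eta}.$$
The cheapest way to carry $|z_e|$ is to fill the copies in order, and $t_i\ge(t-\tau)/(1+\eta)$ for $t\in[t_i,t_{i+1}]$. So when $|z_e|\ge\tau$, the cost paid on the copies of $e$ is at least
$$\int_\tau^{|z_e|}h_e'\Big(\frac{t-\tau}{1+\eta}\Big)dt\ \ge\ h_e(\hat z_e).$$
When $|z_e|<\tau$, we have $h_e(\hat z_e)=0$.

Finally, $\hat z$ differs from $z/(1+\eta)$ by at most $\tau$ on each edge, so $\|d-B^\top\hat z\|_1\le1-2F+3\eta$. Altogether,
$$\Phi(\hat z)\le(H^*+2\eta)+(1-2F^*+9\eta)=\Phi(z^*)+11\eta.\qquad∎$$
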